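\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{notation}[Thm]{Notation}
\newtheorem{Asu}[Thm]{Assumption}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}[section]
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}

\title[Long K\"ahler Manifolds]{Bonnet-Myers Estimate, Parallel Forms and Long K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, up to an additive error less than $1$, the optimal diameter bound for closed K\"ahler manifolds of complex dimension $m\geq 2$ with $\Ric\geq g$. It is $\pi\sqrt{2m}-O(1)$, and the conjectured bound $\pi\sqrt m$ fails for every $m\geq2$. The counterexamples are smooth metrics on the quadric that collapse to an interval of length $2\sqrt{2m+2}\arctan\sqrt m$, and we prove that no longer interval occurs as a limit. We also obtain the sharp diameter bound for manifolds of dimension $n\geq5$ with a parallel $p$-form.
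\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In this paper we study the diameter of closed manifolds that have positive Ricci curvature and a parallel form. For K\"ahler manifolds we find the optimal bound up to an additive error less than $1$, and we find it exactly for those that collapse to an interval.

The starting point is the following classical result.
\begin{Thm}[Bonnet-Myers, Cheng \cite{Che}]\label{myers}
If an $n$-dimensional closed Riemannian manifold $(M,g)$ satisfies $\Ric\geq g$, then $\diam(M)\leq\pi\sqrt{n-1}$. Equality holds only for the round sphere $S^n(\sqrt{n-1})$.
\end{Thm}

Under the same hypothesis, the first positive eigenvalue of the Laplacian satisfies $\lambda_1(g)\geq n/(n-1)$, and the effect of a parallel form on this estimate is well understood. Grosjean \cite{Gr} obtained $\lambda_1(g)\geq (n-p)/(n-p-1)$ from a non-trivial parallel $p$-form with $2\leq p\leq n/2$. Aino \cite{Ai} extended this to almost parallel forms and studied the almost equality case. For K\"ahler manifolds, Lichnerowicz proved the sharp estimate
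\begin{equation}\label{lich}
\lambda_1(g)\geq 2
\end{equation}
(see \cite[Theorem 11.49]{Be}). The sharp bound for the volume of a K\"ahler manifold with $\Ric\geq g$ is also known: by Zhang \cite{Zh}, it is the volume of $\CP^m$.

Much less is known about the diameter. Put
$$
D_m:=\sup\{\diam(M,g): (M,g)\text{ is closed and K\"ahler},\ \dim_{\mathbb C}M=m,\ \Ric\geq g\}.
$$
Under a positive lower bound on the bisectional curvature, $\CP^m$ has the largest diameter \cite{LW}. This is false under a Ricci bound. With $\Ric=g$, the diameter of $\CP^m$ is $\pi\sqrt{(m+1)/2}$, whereas $(\CP^1)^m$ and the symmetric quadric have diameter $\pi\sqrt m$. In the other direction, Liu \cite{Liu} showed that $D_m<\pi\sqrt{2m-1}$ for $m\geq2$. Explicit improvements were given by Baudoin-Munteanu \cite{BM} and Chakraborty-Wang-Wu \cite{CWW}. For large $m$, these upper bounds and the examples still differ by a factor close to $\sqrt2$. This is the factor that \eqref{lich} suggests one should gain, and the following has been proposed.
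\begin{Conj}[see \cite{CWW}]\label{conj}
We have $D_m=\pi\sqrt m$.
\end{Conj}

We disprove this conjecture in every dimension $m\geq2$. Put
$$
L_m:=2\sqrt{2m+2}\,\arctan\sqrt m,
$$
and let $\nu_m$ be the probability measure on $[0,L_m]$ whose density is proportional to
$$
\sin^{2m-1}\theta\,\cos\theta,\qquad \theta=\frac{\min\{r,L_m-r\}}{\sqrt{2m+2}}.
$$
We have $L_m>\pi\sqrt m$ for all $m\geq2$ (see Lemma \ref{model}).

\begin{Main}\label{M1}
For every $m\geq2$, the smooth quadric $Q^m\subset\CP^{m+1}$ carries smooth K\"ahler metrics $g_\epsilon$ with $\Ric_{g_\epsilon}\geq g_\epsilon$ that converge, with their normalized volume measures, to $([0,L_m],\nu_m)$ in the measured Gromov-Hausdorff sense as $\epsilon\to0$. In particular,
$$
\lim_{\epsilon\to0}\diam(Q^m,g_\epsilon)=L_m>\pi\sqrt m.
$$
\end{Main}

These examples are nearly optimal. Let $x_m\in(0,1)$ be the positive root of $x^2+\frac{2}{m-1}x=\frac1{2m-1}$, and put $U_m:=2\sqrt{2m-1}\arccos x_m$.

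\begin{Main}\label{M2}
For every $m\geq2$, we have
$$
L_m\leq D_m\leq U_m<L_m+1.
$$
As $m\to\infty$, we have
$$
\pi\sqrt{2m}-2\sqrt2-o(1)\leq D_m\leq\pi\sqrt{2m}-2+o(1).
$$
\end{Main}

Thus the K\"ahler condition, which almost doubles the bound on $\lambda_1$ in high dimensions, lowers the bound on the diameter only by a bounded amount. The first values, rounded to two decimals, are as follows.
\begin{equation}\label{table}
\begin{array}{c|ccccccc}
m&2&3&4&5&6&7&8\\ \hline
\pi\sqrt m&4.44&5.44&6.28&7.02&7.70&8.31&8.89\\
L_m&4.68&5.92&7.00&7.97&8.85&9.68&10.45\\
U_m&4.90&6.26&7.40&8.42&9.34&10.19&10.98\\
\pi\sqrt{2m-1}&5.44&7.02&8.31&9.42&10.42&11.33&12.17
\end{array}
\end{equation}

For manifolds that collapse to an interval, $L_m$ is the exact constant. No symmetry is assumed in the following theorem.

\begin{Main}\label{M3}
Take $m\geq2$ and $\ell>0$. The interval $[0,\ell]$ is a Gromov-Hausdorff limit of closed K\"ahler manifolds of complex dimension $m$ with $\Ric\geq g$ if and only if $\ell\leq L_m$. If $\ell=L_m$, the normalized volume measures converge to $\nu_m$.
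\end{Main}

Finally, we give the counterpart of Grosjean's theorem for the diameter.

\begin{Main}\label{M4}
Take integers $n\geq5$ and $2\leq p\leq n/2$. If an $n$-dimensional closed Riemannian manifold $(M,g)$ with $\Ric\geq g$ has a non-trivial parallel $p$-form, then
$$
\diam(M)\leq\pi\sqrt{n-2},
$$
with equality if and only if $M$ is isometric to $S^p(\sqrt{p-1})\times S^{n-p}(\sqrt{n-p-1})$. For $n=4$ and $p=2$, the inequality is false.
\end{Main}

\begin{Rem}
We comment on the results and on the origin of the ideas.
\begin{itemize}
\item We expect that $D_m=L_m$, but we do not prove this.
\item Each half of $([0,L_m],\nu_m)$ is the radial quotient of a ball in $\CP^m$ with first Dirichlet eigenvalue $2$. The two halves meet at the level of a fixed component, of complex codimension two, of a circle action. This pattern is modeled on the Calabi-Yau metrics collapsing to an interval of Hein-Sun-Viaclovsky-Zhang \cite{HSVZ} and Sun-Zhang \cite{SZ}. We use no gluing. Our metrics are rescaled solutions of Aubin's continuity equation, at a small time and with a very degenerate reference metric.
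\item The bound $D_m\leq U_m$ combines \eqref{lich} with Cheng's argument on two disjoint balls \cite{Che}. The use of \eqref{lich} to improve the diameter bound already appears in \cite{BM}.
\end{itemize}
\end{Rem}

The paper is organized in the following way.

In section 2, we collect facts about limit spaces, two Bochner formulas, and the properties of the model interval.

In section 3, we prove the upper bounds in Main Theorems \ref{M2} and \ref{M4}.

In section 4, we prove Main Theorem \ref{M1}. We define the metrics in subsection 4.1, and show in subsection 4.2 that the moment map almost attains equality in \eqref{lich}. In subsection 4.3, we show that every Lipschitz function is almost a function of the moment map. In subsection 4.4, we identify the limit.

In section 5, we prove Main Theorem \ref{M3}.

\section{Preliminaries}
\subsection{Limit Spaces}
All manifolds are connected. On a closed Riemannian manifold, $\mu$ denotes the volume measure normalized to total mass one, and $\|\cdot\|_q$ denotes the norm of $L^q(\mu)$.

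Let $(M_i,g_i)$ be closed $n$-dimensional Riemannian manifolds with $\Ric\geq g_i$. After passing to a subsequence, they embed isometrically in a compact metric space $Z$ in such a way that $M_i$ converges to a geodesic space $X\subset Z$ in the Hausdorff distance, and $\mu_i$ converges weakly to a measure $\mu$ with support $X$. A bounded sequence $f_i\in L^2(\mu_i)$ converges \emph{weakly} to $f\in L^2(\mu)$ if $f_i\mu_i\to f\mu$ weakly. It converges \emph{strongly} if in addition $\|f_i\|_2\to\|f\|_2$. We use the following known results. See \cite{CC,Ho,GMS,AH} for (i)--(iii), and \cite[Theorem A.2]{CM} for (iv), which only uses that $X$ is a $\mathrm{CD}(0,n)$ space.

\begin{Thm}\label{conv}
In this situation, the following hold.
\begin{itemize}
\item[(i)] An $L^2$-bounded sequence has a weakly convergent subsequence, and the norm is lower semicontinuous along it. If $f_i\to f$ weakly and $h_i\to h$ strongly, then $\int f_ih_i\,d\mu_i\to\int fh\,d\mu$. Strong convergence of uniformly bounded functions is preserved by products and by composition with continuous functions.
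\item[(ii)] If $\|f_i\|_2+\|\nabla f_i\|_2$ is bounded, then a subsequence converges strongly to some $f\in H^{1,2}(X)$, and $\|\nabla f\|_2\leq\liminf\|\nabla f_i\|_2$ along it.
\item[(iii)] Suppose that $X$ is not a point. Then $\lambda_1(g_i)\to\lambda_1(X)$, and the eigenfunctions on $X$ are Lipschitz. If $f_i$ is a first eigenfunction with $\|f_i\|_2=1$, then $\|f_i\|_\infty$, $\|\nabla f_i\|_\infty$ and $\|\nabla^2f_i\|_2$ are bounded. Along a subsequence, $f_i$ converges uniformly to a first eigenfunction $f$ of $X$, and $|\nabla f_i|\to|\nabla f|$ strongly.
\item[(iv)] If $X=[0,\ell]$ with $\ell>0$, then $\mu=a(r)\,dr$, where $a^{1/(n-1)}$ is positive and concave on $(0,\ell)$.
\end{itemize}
\end{Thm}
In case (iv), we have $|\nabla f|=|f'|$ for $f\in H^{1,2}(X)$.

\subsection{Calculus on K\"ahler Manifolds}
On a K\"ahler manifold, the Bochner formula splits into two identities (cf. \cite[Section 2]{Liu}). We need the following consequence.

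\begin{Lem}\label{boch}
Let $(M,g,J)$ be a K\"ahler manifold of complex dimension $m\geq2$ with $\Ric\geq g$, and suppose that $\dv\nabla f=-\lambda f$. Regard $H=\nabla^2f$ as an endomorphism, and put $H^\pm:=H\mp JHJ$. At a given point, take a unit vector $e$ with $\nabla f=|\nabla f|e$, and put $\alpha:=\langle He,e\rangle$ and $\beta:=\langle HJe,Je\rangle$. Then $\langle H^\pm e,e\rangle=\alpha\pm\beta$, and
\begin{align*}
\dv(H^+\nabla f)&\geq(\alpha+\beta)^2+\frac{(\lambda f+\alpha+\beta)^2}{m-1}-\lambda|\nabla f|^2,\\
\dv(H^-\nabla f)&\geq(\alpha-\beta)^2+(2-\lambda)|\nabla f|^2.
\end{align*}
\end{Lem}
\begin{proof}
Every vector field $Y$ satisfies
$$
\dv(\nabla_YY)=\tr(\nabla Y\circ\nabla Y)+Y(\dv Y)+\Ric(Y,Y).
$$
Apply this to $\nabla f$ and to the divergence free field $J\nabla f$. With $\widehat H:=-JHJ$, we get
\begin{align*}
\dv(H\nabla f)&=|H|^2-\lambda|\nabla f|^2+\Ric(\nabla f,\nabla f),\\
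\dv(\widehat H\nabla f)&=\langle H,\widehat H\rangle-\Ric(\nabla f,\nabla f).
\end{align*}
Since $|\widehat H|=|H|$, their sum and difference are
\begin{align*}
\dv(H^+\nabla f)&=\tfrac12|H^+|^2-\lambda|\nabla f|^2,\\
\dv(H^-\nabla f)&=\tfrac12|H^-|^2-\lambda|\nabla f|^2+2\Ric(\nabla f,\nabla f).
\end{align*}
The diagonal entries of $H^-$ in the directions $e$ and $Je$ are $\pm(\alpha-\beta)$. Those of $H^+$ are both $\alpha+\beta$, and the trace of $H^+$ over the remaining $2m-2$ directions is $-2(\lambda f+\alpha+\beta)$. The Cauchy-Schwarz inequality finishes the proof.
\end{proof}

\subsection{The Model Interval}
For $y\in[-1,1]$, define
$$
P(y):=\frac m2(1-|y|)^{m-1},\quad
\varphi(y):=\frac{(1-|y|)(1+m|y|)}{m(m+1)},\quad
R(y):=\int_{-1}^y\frac{ds}{\sqrt{2\varphi(s)}}.
$$

\begin{Lem}\label{model}
For $m\geq2$, the following hold.
\begin{itemize}
\item[(i)] $P(y)\varphi(y)=\int_y^1sP(s)\,ds$ and $\int_{-1}^1\varphi P\,dy=\int_{-1}^1y^2P\,dy$.
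\item[(ii)] $R$ is a homeomorphism onto $[0,L_m]$ with $R(0)=L_m/2$, and it maps the measure $P\,dy$ to $\nu_m$.
\item[(iii)] $L_m>\pi\sqrt m$.
\end{itemize}
\end{Lem}
\begin{proof}
The first identity in (i) is a direct integration, and the second follows from it by Fubini's theorem. For (ii), substitute $1-|y|=\frac{m+1}m\sin^2\theta$ with $0\leq\theta\leq\theta_m:=\arctan\sqrt m$. Then
$$
\sqrt{2\varphi}=\frac{\sqrt{2m+2}}m\sin\theta\cos\theta,\qquad \frac{|dy|}{\sqrt{2\varphi}}=\sqrt{2m+2}\,|d\theta|,
$$
which gives (ii). Finally, $L_m=2\sqrt{2m}\,\theta_m/\sin\theta_m$. Since $\theta/\sin\theta$ is increasing and $\theta_m>\pi/4$, we get (iii).
\end{proof}

\section{Diameter Estimates}
In this section, we prove Main Theorems \ref{M2} and \ref{M4}, apart from the bound $D_m\geq L_m$ and the assertion about $n=4$. Both of these follow at once from Main Theorem \ref{M1}.

\subsection{K\"ahler Manifolds}
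We write $k:=2m-1$ in this subsection.

\begin{Prop}\label{upper}
We have $D_m\leq U_m$ for all $m\geq2$.
\end{Prop}
\begin{proof}
Let $(M,g)$ be as in the definition of $D_m$, and take $o\in M$. On the ball $B$ of radius $U_m/2$ around $o$, define
$$
x:=\cos\frac{d(o,\cdot)}{\sqrt k},\qquad F:=x^2+\frac{2x}{m-1}-\frac1k.
$$
Then $F>0$ on $B$, and $F$ extends by zero to a Lipschitz function on $M$. By the Laplacian comparison theorem, we have
$$
k\dv\nabla F\geq2(1-x^2)-2mx\Big(2x+\frac2{m-1}\Big)=-2kF+4x(1-x)
$$
on $B$ in the sense of distributions. Testing this against $F$ gives $\|\nabla F\|_2^2<2\|F\|_2^2$. If $\diam(M)>U_m$, there are two such functions with disjoint supports. A non-zero linear combination of them has mean zero, which contradicts \eqref{lich}.
\end{proof}

\begin{Lem}\label{num}
We have $U_m<L_m+1$ for $m\geq2$, and $U_m<\pi\sqrt{2m-2}$ for $m\geq3$. Moreover, $L_m=\pi\sqrt{2m}-2\sqrt2+o(1)$ and $U_m=\pi\sqrt{2m}-2+o(1)$.
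\end{Lem}
\begin{proof}
Put $b_m:=\sqrt k/(m-1)$, which decreases to $0$. Then $\sqrt k\,x_m=\sqrt{1+b_m^2}-b_m$ increases to $1$, and the expansions follow. We also have
$$
U_m\leq\pi\sqrt k-2\sqrt k\,x_m\leq\pi\sqrt k-2+2b_m.
$$
For $m\geq3$,
$$
2\sqrt k\,x_m\geq3-\sqrt5>\pi(\sqrt5-2)\geq\pi(\sqrt k-\sqrt{k-1}),
$$
and so $U_m<\pi\sqrt{2m-2}$. Next,
$$
L_m\geq\sqrt{k+3}\,\Big(\pi-\frac2{\sqrt m}\Big)\geq\pi\sqrt{k+3}-2\sqrt2-\frac{\sqrt2}m.
$$
For $m\geq9$, we have $2\sqrt k(\sqrt{k+3}+\sqrt k)\leq8m-1\leq3\pi(m-1)$, and hence $2b_m\leq\pi(\sqrt{k+3}-\sqrt k)$. Thus $U_m-L_m\leq2\sqrt2-2+\sqrt2/m<1$. The cases $m\leq8$ are listed in \eqref{table}.
\end{proof}

\subsection{Parallel $p$-form}
\begin{proof}[Proof of Main Theorem \ref{M4} for $n\geq5$]
The universal cover $\widetilde M$ is compact, and $\diam(M)\leq\diam(\widetilde M)$.

Suppose first that $\widetilde M$ has $j\geq2$ de Rham factors. Applying Theorem \ref{myers} to each factor, we get $\diam(\widetilde M)^2\leq\pi^2(n-j)$. If $\diam(M)=\pi\sqrt{n-2}$, then $j=2$ and $\widetilde M=S^l(\sqrt{l-1})\times S^{n-l}(\sqrt{n-l-1})$ for some $l$. The parallel $p$-form forces $p\in\{l,n-l\}$. Each point of this product has only one point at distance $\pi\sqrt{n-2}$. Hence an endpoint of a diameter of $M$ has only one lift, and $M=\widetilde M$. Conversely, this product attains equality.

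Suppose next that $\widetilde M$ is irreducible. We show that the inequality is strict. The holonomy group is not $\mathrm{SO}(n)$, and $\widetilde M$ is not Ricci flat. By Berger's classification \cite[Chapter 10]{Be}, $\widetilde M$ is K\"ahler, quaternionic K\"ahler with $n\geq8$, or symmetric. The K\"ahler case follows from Proposition \ref{upper} and Lemma \ref{num}.

In the other two cases $\widetilde M$ is Einstein, so we may assume $\Ric=g$. Let $\gamma$ be a minimal geodesic of length $d$. If the Jacobi operator has trace at least $\kappa>0$ on a parallel subbundle of rank $l$ of the normal bundle of $\gamma$, then $d\leq\pi\sqrt{l/\kappa}$ by the second variation formula.

In the quaternionic K\"ahler case, the trace on the span of $I\dot\gamma,J\dot\gamma,K\dot\gamma$ is $12/(n+8)$ (see \cite{KLZ}). Hence $d\leq\frac\pi2\sqrt{n+8}<\pi\sqrt{n-2}$.

The only symmetric space of rank one that remains is the Cayley plane, whose diameter is $3\pi<\pi\sqrt{14}$. If the rank is at least two, the Jacobi operator is parallel and has at most $n-2$ non-zero eigenvalues, so the largest one is at least $1/(n-2)$. Equality would mean that all the roots have the same non-zero absolute value on $\dot\gamma$. This is impossible, because an irreducible root system of rank at least two contains two roots whose sum is a root. Thus $d<\pi\sqrt{n-2}$.
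\end{proof}

\section{Long Metrics on the Quadric}
In this section, we prove Main Theorem \ref{M1}. We fix $m\geq2$, and $C$ denotes positive constants that depend only on $m$.

\subsection{The Metrics}
We use two results of Tian \cite{Ti}. The second one is his estimate along Aubin's continuity path \cite{Au} in terms of the $\alpha$-invariant, which is positive and does not depend on the reference metric.

\begin{Thm}[\cite{Ti}]\label{tian}
The following hold.
\begin{itemize}
\item[(i)] For a closed K\"ahler manifold $(N,\omega)$, there are $c_1,c_2>0$ such that every $\omega$-plurisubharmonic function $\phi$ with mean zero satisfies $\int_Ne^{c_1|\phi|}\,d\mu\leq c_2$.
\item[(ii)] For a Fano manifold $N$, there is $\tau_0\in(0,1)$ such that, for every K\"ahler form $\omega_0\in2\pi c_1(N)$ and every $\tau\in(0,\tau_0)$, the equation
$$
\Ric(\omega_\tau)=\tau\omega_\tau+(1-\tau)\omega_0
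$$
has a smooth K\"ahler solution $\omega_\tau$. The solution given by the continuity method is invariant under the automorphisms that preserve $\omega_0$.
\end{itemize}
\end{Thm}

Write $z=(z_1,\ldots,z_m)$ and $s(z):=z_1^2+\cdots+z_m^2$, and let
$$
Q=Q^m:=\{[u:v:z]\in\CP^{m+1}:uv=s(z)\}.
$$
Its canonical bundle is $\mathcal O(-m)$. It carries the circle action $[e^{i\vartheta}u:e^{-i\vartheta}v:z]$ and the involution that exchanges $u$ and $v$. For small $\epsilon>0$, put
$$
\eta:=e^{-1/\epsilon^2},\qquad N_\epsilon:=|z|^2+\eta(|u|^2+|v|^2).
$$
Apply Theorem \ref{tian} (ii) with $\omega_0=m\ddb\log N_\epsilon$ and $\tau=\epsilon/m$, and put $\omega:=\tau\omega_\tau$. Then
\begin{equation}\label{twist}
\Ric(\omega)=\omega+(m-\epsilon)\ddb\log N_\epsilon\geq\omega.
\end{equation}
We define $g_\epsilon$ to be the metric with K\"ahler form $\omega$. It is smooth and satisfies $\Ric\geq g_\epsilon$. In homogeneous coordinates, $\omega=\ddb\Phi$, where $\Phi-\epsilon\log N_\epsilon$ is a smooth function on $Q$ that is invariant under the circle action and the involution.

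\begin{notation}
Put $B:=\CP^{m-1}$, $\omega_B:=\ddb\log|z|^2$ and $S:=\{s=0\}\subset B$. Let $\sigma$ be the normalized volume measure of $\omega_B$. On $\{uv\neq0\}\subset Q$, define
$$
t:=\epsilon\log\frac{|u|}{|v|},\qquad\psi:=\Phi-\epsilon\log|z|^2,\qquad\chi:=(m-\epsilon)\log\frac{N_\epsilon}{|z|^2}.
$$
The map $(t,[z])$ identifies the quotient of $\{uv\neq0\}$ by the circle with $\mathbb R\times(B\setminus S)$. We regard invariant functions as functions of $(t,z)$.
\end{notation}

Since $|u|^2+|v|^2=2|s(z)|\cosh(t/\epsilon)$, we have
\begin{equation}\label{chi}
\chi=(m-\epsilon)\log\Big(1+2\eta\frac{|s(z)|}{|z|^2}\cosh\frac t\epsilon\Big).
\end{equation}
Thus $\chi$ is even and convex in $t$. As $|s(z)|\leq|z|^2$, our choice of $\eta$ gives
\begin{equation}\label{chi0}
\lim_{\epsilon\to0}\ \sup_{|t|\leq T}\,(|\chi|+|\chi_t|)=0\qquad\text{for every }T>0.
\end{equation}

For fixed $z$ with $s(z)\neq0$, the curve $\{uv=s(z)\}$ is an orbit of the complexified action. It has the holomorphic coordinate $t/(2\epsilon)+i\vartheta$, where $\vartheta=\arg u$. The metric induced on it is
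\begin{equation}\label{orbit}
\tfrac12\psi_{tt}\,(dt^2+4\epsilon^2d\vartheta^2).
\end{equation}
In particular $\psi$ is convex in $t$, and the involution shows that it is even in $t$.

\begin{Lem}\label{vol}
The distribution of $(t,z)$ under $\mu$ is $c_\epsilon e^{-\psi-\chi}\,dt\,d\sigma$ for some constant $c_\epsilon>0$.
\end{Lem}
\begin{proof}
In the chart $z_m=1$, let $\Omega=u^{-1}du\wedge dz_1\wedge\cdots\wedge dz_{m-1}$ be the Poincar\'e residue. Since $K_Q=\mathcal O(-m)$, the expression $e^{-\Phi}N_\epsilon^{-(m-\epsilon)}|\Omega|^2$ extends to a smooth positive volume form on $Q$. Its Ricci form equals $\Ric(\omega)$ by \eqref{twist}, so it is a constant multiple of $\omega^m$. It can be written as
$$
e^{-\psi-\chi}\,\Big|\frac{du}u\Big|^2\,\frac{|dz_1\wedge\cdots\wedge dz_{m-1}|^2}{|z|^{2m}},
$$
and the last factor is a multiple of $\sigma$. Integrating over $\vartheta$ gives the lemma.
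\end{proof}

\subsection{The Moment Map}
Define
$$
y:=\frac1{2\epsilon}\frac d{d\rho}\Big|_{\rho=0}\Phi(e^\rho u,e^{-\rho}v,z)\in C^\infty(Q).
$$
This is a constant multiple of a Hamiltonian for the circle action, and $y=\psi_t$ on $\{uv\neq0\}$. Its gradient is tangent to the complexified orbits, so \eqref{orbit} gives
\begin{equation}\label{grad}
|\nabla y|^2=2\psi_{tt}.
\end{equation}

\begin{Lem}\label{mom}
The following hold.
\begin{itemize}
\item[(i)] We have $|y|\leq1$, and the distribution of $y$ under $\mu$ is $P(y)\,dy$.
\item[(ii)] We have $\mu(\{|t|\geq T\})\leq(m+1)T^{-1/2}$ for all $T>0$.
\item[(iii)] We have $\lim_{\epsilon\to0}\|\nabla y\|_2^2=2\int_{-1}^1y^2P\,dy$.
\end{itemize}
\end{Lem}
\begin{proof}
The fixed set of the action consists of $[1:0:0]$, $[0:1:0]$ and $\{u=v=0\}$, where $y$ equals $1$, $-1$ and $0$, respectively. All the weights at the isolated maximum are equal. By the Duistermaat-Heckman theorem \cite{DH}, the reduced space at a level $y\in(0,1)$ is $\CP^{m-1}$, with a symplectic class proportional to $1-y$. Hence the density of the distribution on $(0,1)$ is proportional to $(1-y)^{m-1}$. The involution changes the sign of $y$, and $\{y=0\}$ is a null set. This proves (i).

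For fixed $z$, let $p_z(t)$ be the probability density proportional to $e^{-\psi-\chi}$. It is even and non-increasing in $|t|$, so $p_z(T)\leq1/(2T)$. Both $y=\psi_t$ and $\chi_t$ have the sign of $t$. Therefore
\begin{equation}\label{tail}
\int_{|t|\geq T}(|y|+|\chi_t|)\,p_z\,dt=\int_{|t|\geq T}|p_z'|\,dt=2p_z(T)\leq\frac1T.
\end{equation}
By Lemma \ref{vol}, the set $\{|t|\geq T,\ |y|\geq T^{-1/2}\}$ thus has measure at most $T^{-1/2}$. By (i), the set $\{|y|\leq T^{-1/2}\}$ has measure at most $mT^{-1/2}$. This proves (ii).

From \eqref{chi0} and \eqref{tail}, we get $\|\chi_t\|_1\to0$. By \eqref{grad} and integration by parts in $t$,
$$
\|\nabla y\|_2^2=2\int_Q\psi_{tt}\,d\mu=2\int_Qy(y+\chi_t)\,d\mu,
$$
and (iii) follows.
\end{proof}

\subsection{Collapsing of the Level Sets}
For $t\in\mathbb R$, consider the hyperplane section $Q_t:=Q\cap\{u=e^{t/\epsilon}v\}$. It is smooth, and $z$ does not vanish on it. The projection $\pi\colon Q_t\to B$ is a double cover branched along $S$, and its covering involution is the action of $-1\in S^1$. Thus an invariant continuous function on $Q_t$ descends to a continuous function on $B$.

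On $Q_t$, we have $\omega=\epsilon\pi^*\omega_B+\ddb\psi$ with $\psi$ smooth. This has two consequences. First, $\psi(t,\cdot)/\epsilon$ is $\omega_B$-plurisubharmonic on $B\setminus S$, and hence on $B$ by continuity. Second,
\begin{equation}\label{small}
\int_{Q_t}\omega\wedge\pi^*\omega_B^{m-2}\leq C\epsilon.
\end{equation}

Put $\bar\psi(t):=\int_B\psi(t,z)\,d\sigma$, and add a constant to $\Phi$ so that $\bar\psi(0)=0$. In the rest of this section, we fix a sequence $\epsilon_i\to0$, mark the corresponding objects with the index $i$, and pass to subsequences freely.

\begin{Lem}\label{pot}
There is a convex function $\psi_0\in C^2(\mathbb R)$ such that the following hold along a subsequence.
\begin{itemize}
\item[(i)] We have $\bar\psi_i\to\psi_0$ and $\bar\psi_i'\to\psi_0'$ pointwise.
\item[(ii)] The distribution of $(t,z)$ under $\mu_i$ converges in total variation to $p(t)\,dt\,d\sigma$, where $p$ is the probability density proportional to $e^{-\psi_0}$.
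\item[(iii)] We have $\|y_i-\psi_0'(t)\|_1\to0$.
\item[(iv)] The map $\psi_0'\colon\mathbb R\to(-1,1)$ is a bijection, and $\psi_0''=\varphi(\psi_0')$.
\end{itemize}
\end{Lem}
\begin{proof}
The functions $\bar\psi_i$ are convex and $1$-Lipschitz, so a subsequence converges locally uniformly to a convex function $\psi_0$. Theorem \ref{tian} (i), applied on $B$ to $(\psi(t,\cdot)-\bar\psi(t))/\epsilon$, gives
\begin{equation}\label{osc}
\int_B\Big(|\psi-\bar\psi|+\big|e^{-(\psi-\bar\psi)}-1\big|\Big)\,d\sigma\leq C\epsilon
\end{equation}
for all $t$ and all small $\epsilon$. Together with \eqref{chi0}, this shows that $e^{-\psi_i-\chi_i}\to e^{-\psi_0}$ in $L^1([-T,T]\times B)$ for every $T$. No mass escapes to infinity by Lemma \ref{mom} (ii). Hence Lemma \ref{vol} gives (ii).

By convexity, for every $\delta>0$ we have
$$
\frac{\psi_i(t,z)-\psi_i(t-\delta,z)}\delta\leq y_i(t,z)\leq\frac{\psi_i(t+\delta,z)-\psi_i(t,z)}\delta.
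$$
By \eqref{osc}, it follows that $y_i(t,\cdot)\to\psi_0'(t)$ in $L^1(\sigma)$ whenever $\psi_0$ is differentiable at $t$. Combining this with (ii) and $|y_i|\leq1$, we get (iii).

By (iii) and Lemma \ref{mom} (i), the non-decreasing function $\psi_0'$ maps $p\,dt$ to $P\,dy$. These densities are continuous and positive on $\mathbb R$ and on $(-1,1)$, respectively. Hence $\psi_0'$ is a $C^1$ diffeomorphism onto $(-1,1)$, and $P(\psi_0')\psi_0''=p$. In particular, (i) holds. Since $p'=-\psi_0'p$, Lemma \ref{model} (i) gives
$$
p(t)=\int_t^\infty\psi_0'\,p=\int_{\psi_0'(t)}^1yP(y)\,dy=P(\psi_0'(t))\,\varphi(\psi_0'(t)).
$$
This proves (iv).
\end{proof}

\begin{Prop}\label{lip}
Let $f_i$ be uniformly bounded $1$-Lipschitz functions on $(Q,g_{\epsilon_i})$. Then there is a $1$-Lipschitz function $G$ on $[0,L_m]$ such that $\|f_i-G(R(y_i))\|_1\to0$ along a subsequence.
\end{Prop}
\begin{proof}
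By \eqref{orbit} and \eqref{grad}, the circle orbits have length $2\pi\epsilon_i|\nabla y_i|$. This tends to zero in $L^2$ by Lemma \ref{mom} (iii). After averaging, we may therefore assume that $f_i$ is invariant. Put $\bar f_i(t):=\int_Bf_i(t,z)\,d\sigma$.

On $Q_t$, we have $\sqrt{-1}\,\partial f_i\wedge\bar\partial f_i\leq\omega$ almost everywhere. By \eqref{small}, the Dirichlet energy of $f_i(t,\cdot)$ on $(B\setminus S,\omega_B)$ is at most $C\epsilon_i$. The function is bounded and $S$ has real codimension two, so $f_i(t,\cdot)\in H^{1,2}(B)$. The Poincar\'e inequality on $B$ gives
\begin{equation}\label{poin}
\int_B|f_i(t,z)-\bar f_i(t)|^2\,d\sigma\leq C\epsilon_i\qquad\text{for all }t.
\end{equation}

For $t_1<t_2$, by \eqref{orbit} and the Cauchy-Schwarz inequality,
$$
|\bar f_i(t_2)-\bar f_i(t_1)|\leq\int_B\int_{t_1}^{t_2}\sqrt{\frac{(\psi_i)_{tt}}2}\,dt\,d\sigma
\leq\sqrt{\frac{(t_2-t_1)(\bar\psi_i'(t_2)-\bar\psi_i'(t_1))}2}.
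$$
As $|\bar\psi_i'|\leq1$, a subsequence of $\bar f_i$ converges locally uniformly to a function $f_0$. The same inequality holds for $f_0$ and $\psi_0$. Thus $f_0$ is locally Lipschitz, and Lemma \ref{pot} (iv) gives
$$
|f_0'|\leq\sqrt{\psi_0''/2}=(R\circ\psi_0')'.
$$
Hence $f_0=G\circ R\circ\psi_0'$ for a $1$-Lipschitz function $G$. The proposition now follows from \eqref{poin} and Lemma \ref{pot} (ii), (iii).
\end{proof}

\subsection{Gromov-Hausdorff Convergence}
Proposition \ref{lip} bounds distances in the limit from above. The energy of the moment map will give the matching bound from below.

\begin{proof}[Proof of Main Theorem \ref{M1}]
By compactness, it suffices to identify the limit $(X,\mu)$ of an arbitrary convergent sequence $(Q,g_{\epsilon_i},\mu_i)$ with $\epsilon_i\to0$. We use the setting of subsection 2.1.

By Lemma \ref{mom} and Theorem \ref{conv} (ii), a subsequence of $y_i$ converges strongly to a function $y_\infty\in H^{1,2}(X)$. Its distribution is $P\,dy$, and
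$$
\|\nabla y_\infty\|_2^2\leq2\|y_\infty\|_2^2.
$$
In particular, $X$ is not a point and $y_\infty$ has mean zero. We have $\lambda_1(X)\geq2$ by \eqref{lich} and Theorem \ref{conv} (iii). Hence equality holds, and $y_\infty$ is an eigenfunction. It is therefore Lipschitz, and
$$
\Psi:=R\circ y_\infty\colon X\to[0,L_m]
$$
is a continuous surjection that maps $\mu$ to $\nu_m$.

Take $x\in X$, and apply Proposition \ref{lip} to the restrictions of the distance from $x$ in $Z$. In the limit, we get $d(x,\cdot)=G\circ\Psi$ for a $1$-Lipschitz function $G$. This holds almost everywhere, and so everywhere by continuity. Thus
\begin{equation}\label{expand}
d(x,x')\leq|\Psi(x)-\Psi(x')|\qquad\text{for all }x,x'\in X.
\end{equation}
It follows that $\Psi$ is a homeomorphism. Since $X$ is geodesic, it is isometric to an interval $[0,\ell]$, which we orient so that $\Psi$ is increasing.

The function $\Psi$ is locally Lipschitz on $(0,\ell)$, and $\Psi'\geq1$ almost everywhere by \eqref{expand}. By the definition of $R$ and Lemma \ref{model} (i),
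$$
\int_X2\varphi(y_\infty)(\Psi')^2\,d\mu=\|\nabla y_\infty\|_2^2=2\|y_\infty\|_2^2=\int_X2\varphi(y_\infty)\,d\mu.
$$
The density of $\mu$ is positive on $(0,\ell)$ by Theorem \ref{conv} (iv). Hence $\Psi'=1$ almost everywhere, and $\Psi$ is an isometry.
\end{proof}

\section{One-Dimensional Limits}
In this section, we prove Main Theorem \ref{M3}. Shrinking a metric preserves the condition $\Ric\geq g$, so every $\ell\leq L_m$ occurs by Main Theorem \ref{M1}. It remains to prove the upper bound and the equality case.

\begin{Asu}
In this section, $(M_i,g_i)$ are closed K\"ahler manifolds of complex dimension $m\geq2$ with $\Ric\geq g_i$, and $(M_i,\mu_i)$ converges to $([0,\ell],a(r)\,dr)$ with $\ell>0$. We put $A:=a'/a$, which is locally bounded on $(0,\ell)$ by Theorem \ref{conv} (iv).
\end{Asu}

\subsection{Two Riccati Inequalities}
The complex structure leaves an extra function $h$ on the limit. It records the normal curvature of the level sets in the direction $J\nabla r$.

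\begin{Prop}\label{ricc}
There is a function $h$ of locally bounded variation on $(0,\ell)$ such that
\begin{align}
(A-h)'&\leq h(A-h)-\frac{(A-h)^2}{m-1},\label{r1}\\
(A+h)'&\leq-h(A+h)-2\label{r2}
\end{align}
in the sense of distributions.
\end{Prop}
\begin{proof}
Take first eigenfunctions $f_i\to f$ as in Theorem \ref{conv} (iii), with eigenvalues $\lambda^{(i)}\to\lambda$. The function $f$ is monotone, since otherwise a primitive of $|f'|$ would have the same energy and a larger variance. We may assume that it is non-decreasing. The eigenvalue equation reads $af'=-\lambda\int_0^raf$. Hence $f'$ is positive and locally Lipschitz on $(0,\ell)$, and
\begin{equation}\label{ode}
f''=-\lambda f-Af'.
\end{equation}

Define $\alpha_i$ and $\beta_i$ from $f_i$ as in Lemma \ref{boch}, with any measurable choice of $e$ on the critical set. They are bounded in $L^2$, so a subsequence has weak limits $\alpha$ and $\beta$. Take a smooth function $\rho\geq0$ with compact support in $(f(0),f(\ell))$. Multiply the identity
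$$
\dv(|\nabla f_i|^2\nabla f_i)=(2\alpha_i-\lambda^{(i)}f_i)|\nabla f_i|^2
$$
by $\rho(f_i)$, integrate by parts, and let $i\to\infty$ using Theorem \ref{conv} (i) and (iii). We get $(a(f')^3)'=a(2\alpha-\lambda f)(f')^2$. By \eqref{ode}, this means that $\alpha=f''$.

We treat the inequalities of Lemma \ref{boch} in the same way. After integration by parts, their left hand sides become
$$
-\int_{M_i}\rho'(f_i)|\nabla f_i|^2(\alpha_i\pm\beta_i)\,d\mu_i,
$$
and these integrals converge. The integrals of the squares on the right hand sides are lower semicontinuous. Since $f$ is a $C^1$ diffeomorphism on $(0,\ell)$, we obtain
\begin{align}
\big(af'(f''+\beta)\big)'&\geq a\Big((f''+\beta)^2+\frac{(\lambda f+f''+\beta)^2}{m-1}-\lambda(f')^2\Big),\label{l1}\\
\big(af'(f''-\beta)\big)'&\geq a\big((f''-\beta)^2+(2-\lambda)(f')^2\big)\label{l2}
\end{align}
in the sense of distributions. In particular, $f''\pm\beta$ have locally bounded variation, and so does $h:=\beta/f'$.

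By \eqref{ode}, we have $f''\pm\beta=-\lambda f-f'(A\mp h)$. For any function $b$ of locally bounded variation, \eqref{ode} also gives
$$
\frac1a\big(af'(-\lambda f-f'b)\big)'=(\lambda f+f'b)^2-\lambda(f')^2+(f')^2(-b'+Ab-b^2).
$$
With $b=A-h$, this turns \eqref{l1} into \eqref{r1}. With $b=A+h$, it turns \eqref{l2} into \eqref{r2}.
\end{proof}

\subsection{The Length of the Interval}
\begin{notation}
Choose primitives, and define functions on $(0,\ell)$ by
$$
w:=\exp\int h\,dr,\qquad y:=\int w\,dr,\qquad q:=\Big(\frac aw\Big)^{1/(m-1)},\qquad\zeta:=w(A+h).
$$
We use $y$ as a new coordinate.
\end{notation}

We have $dq/dy=q(A-h)/((m-1)w)$, and this function is non-increasing by \eqref{r1}. Thus
\begin{equation}\label{s1}
q\text{ is a positive concave function of }y.
\end{equation}
By \eqref{r2} and $aw=q^{m-1}w^2$, we also have
\begin{equation}\label{s2}
\zeta+2y\text{ is non-increasing},\qquad\frac d{dy}(q^{m-1}w^2)=q^{m-1}\zeta.
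\end{equation}

\begin{Lem}\label{half}
Suppose that $\zeta\leq0$ on $(r_1,\ell)$ for some $r_1\in(0,\ell)$. Normalize $y$ by $y(r_1)=0$, and put $Y:=\lim_{r\to\ell}y(r)$. Then $Y<\infty$ and $\ell-r_1\leq L_m/2$. If equality holds, then on $[0,Y)$ we have $w^2=2Y^2\varphi(y/Y)$, and $q$ is proportional to $Y-y$.
\end{Lem}
\begin{proof}
By \eqref{s2}, we have $\zeta\leq-2y$ on $(0,Y)$. For $0\leq y<Y_1<Y$, we get from \eqref{s2} and \eqref{s1} that
$$
q(y)^{m-1}w(y)^2\geq2\int_y^{Y_1}s\,q(s)^{m-1}\,ds\geq2q(y)^{m-1}\int_y^{Y_1}s\Big(\frac{Y_1-s}{Y_1-y}\Big)^{m-1}ds.
$$
By Lemma \ref{model} (i), this gives $w(y)^2\geq2Y_1^2\varphi(y/Y_1)$. Taking $y=0$, we see that $Y<\infty$. The above inequalities then hold for $Y_1=Y$ as well, and
$$
\ell-r_1=\int_0^Y\frac{dy}w\leq\int_0^1\frac{ds}{\sqrt{2\varphi(s)}}=\frac{L_m}2.
$$
If equality holds here, it holds in both of the above inequalities for $Y_1=Y$. This gives the last assertion.
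\end{proof}

\begin{proof}[Proof of Main Theorem \ref{M3}]
After passing to a subsequence, we may assume that the measures converge. By \eqref{s2}, $\zeta$ is strictly decreasing. Hence there is $r_0\in[0,\ell]$ such that $\zeta>0$ on $(0,r_0)$ and $\zeta<0$ on $(r_0,\ell)$. If $r_0<\ell$, letting $r_1$ decrease to $r_0$ in Lemma \ref{half} gives $\ell-r_0\leq L_m/2$. The reflection $r\mapsto\ell-r$ changes the signs of $A$, $h$ and $\zeta$, and preserves \eqref{r1} and \eqref{r2}. So we also have $r_0\leq L_m/2$, and therefore $\ell\leq L_m$.

Suppose that $\ell=L_m$. Then $r_0=L_m/2$, and equality holds in Lemma \ref{half} on both sides of $r_0$. Since $w$ is continuous at $r_0$, the two values of $Y$ agree, and we rescale $w$ so that $Y=1$. Since $q$ is also continuous, it is proportional to $1-|y|$ on $(-1,1)$, and $w^2=2\varphi(y)$. Thus $r=R(y)$, and $a\,dr=q^{m-1}dy$ equals $P\,dy$. By Lemma \ref{model} (ii), the limit measure is $\nu_m$. This holds for every convergent subsequence, which completes the proof.
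\end{proof}

\begin{thebibliography}{99}
\bibitem{Ai} M. Aino,
Lichnerowicz-Obata estimate, almost parallel $p$-form and almost product manifolds,
arXiv:1904.06533.
\bibitem{AH} L. Ambrosio, S. Honda,
New stability results for sequences of metric measure spaces with uniform Ricci bounds from below,
Measure theory in non-smooth spaces, De Gruyter Open, Warsaw (2017), 1--51.
\bibitem{Au} T. Aubin,
R\'eduction du cas positif de l'\'equation de Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes \`a la d\'emonstration d'une in\'egalit\'e,
J. Funct. Anal. 57 (1984), 143--153.
\bibitem{BM} F. Baudoin, O. Munteanu,
Improved Beckner-Sobolev inequalities on K\"ahler manifolds,
J. Geom. Anal. 31 (2021), 100--131.
\bibitem{Be} A. Besse,
Einstein manifolds,
Springer-Verlag, Berlin (1987).
\bibitem{CM} F. Cavalletti, E. Milman,
The globalization theorem for the curvature-dimension condition,
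Invent. Math. 226 (2021), 1--137.
\bibitem{CWW} S. Chakraborty, X. Wang, T. Wu,
Spectral improvements of geometric inequalities on closed K\"ahler manifolds,
arXiv:2609.03287.
\bibitem{CC} J. Cheeger, T. Colding,
On the structure of spaces with Ricci curvature bounded below. III,
J. Differential Geom. 54 (2000), 37--74.
\bibitem{Che} S.-Y. Cheng,
Eigenvalue comparison theorems and its geometric applications,
Math. Z. 143 (1975), 289--297.
\bibitem{DH} J. J. Duistermaat, G. J. Heckman,
On the variation in the cohomology of the symplectic form of the reduced phase space,
Invent. Math. 69 (1982), 259--268.
\bibitem{GMS} N. Gigli, A. Mondino, G. Savar\'e,
Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows,
Proc. Lond. Math. Soc. (3) 111 (2015), 1071--1129.
\bibitem{Gr} J.-F. Grosjean,
A new Lichnerowicz-Obata estimate in the presence of a parallel $p$-form,
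Manuscripta Math. 107 (2002), 503--520.
\bibitem{HSVZ} H.-J. Hein, S. Sun, J. Viaclovsky, R. Zhang,
Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface,
J. Amer. Math. Soc. 35 (2022), 123--209.
\bibitem{Ho} S. Honda,
Ricci curvature and $L^p$-convergence,
J. Reine Angew. Math. 705 (2015), 85--154.
\bibitem{KLZ} S. Kong, P. Li, D. Zhou,
Spectrum of the Laplacian on quaternionic K\"ahler manifolds,
J. Differential Geom. 78 (2008), 295--332.
\bibitem{LW} P. Li, J. Wang,
Comparison theorem for K\"ahler manifolds and positivity of spectrum,
J. Differential Geom. 69 (2005), 43--74.
\bibitem{Liu} G. Liu,
K\"ahler manifolds with Ricci curvature lower bound,
Asian J. Math. 18 (2014), 69--100.
\bibitem{SZ} S. Sun, R. Zhang,
Complex structure degenerations and collapsing of Calabi-Yau metrics,
arXiv:1906.03368.
\bibitem{Ti} G. Tian,
On K\"ahler-Einstein metrics on certain K\"ahler manifolds with $C_1(M)>0$,
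Invent. Math. 89 (1987), 225--246.
\bibitem{Zh} K. Zhang,
On the optimal volume upper bound for K\"ahler manifolds with positive Ricci curvature (with an appendix by Y. Liu),
arXiv:2001.04169.
\end{thebibliography}

\end{document}
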